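\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Best approximation by Fubini--Study metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We find the optimal rate in Tian's approximation theorem for K\"ahler metrics of finite smoothness: a metric has H\"older--Zygmund regularity $\alpha>0$ exactly when its distance from the Fubini--Study metrics of level $k$ is $O((k\log k)^{-\alpha/2})$. For potentials we also find the sharp constant.
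\end{abstract}
\maketitle

\section{Introduction}

Let $L$ be an ample line bundle over a compact connected complex manifold $X$ of dimension $n$. We write hermitian metrics on $L$ additively, as \emph{weights} $\phi$, so a section given locally by a function $s$ has square norm $|s|^2e^{-\phi}$. Call a continuous weight \emph{K\"ahler} if $\omega_\phi=i\partial\bar\partial\phi$ is a continuous positive form. For large $k$, each basis $\{s_j\}$ of $H^0(L^k)$ defines a Fubini--Study weight
$$u=\frac1k\log\sum_j|s_j|^2,$$
and we denote the set of these by $\B_k$. The errors of best approximation to $\phi$ and to its curvature are
$$E_k(\phi)=\inf_{u\in\B_k}\sup_X|\phi-u|,\qquad E_k(\omega_\phi)=\inf_{u\in\B_k}\sup_X|\omega_\phi-\omega_u|.$$

For smooth K\"ahler $\phi$ both tend to zero, by the theorem of Tian \cite{Ti}, and the Bergman kernel expansion of Catlin \cite{Ca} and Zelditch \cite{Ze} gives the rate $O(k^{-2})$. Donaldson \cite{Do} showed that they decay faster than every power of $k$, and likened the process to truncating a Fourier series. For less regular weights there are estimates for the Bergman approximants by Dinh--Ma--Marinescu \cite{DMM}, Zhou \cite{Zh} and B\l ocki--Darvas \cite{BD}. These results concern particular sequences of approximants. They leave open the problem that Jackson and Bernstein solved for trigonometric polynomials: what is the best possible rate for a given smoothness, and does the rate determine the smoothness? We solve this problem, and identify the frequency at which the truncation in Donaldson's analogy takes place.

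The answer can be guessed from the weight $|z|^2$ on $\C$. The operator $Ws(z)=e^{k\bar az-k|a|^2/2}s(z-a)$ is unitary on the entire functions in $L^2(e^{-k|z|^2})$, and for $a\ne0$ its spectrum is the whole circle. Up to a constant independent of $a$, its kernel restricts to the diagonal as
$$e^{k|z|^2}\,e^{-|\xi|^2/8k}\,e^{i\xi\cdot z},$$
where $\xi$ is a real covector of length $2k|a|$. So $e^{k|z|^2}(1+c\cos\xi\cdot z)$ comes from the operator $1+ce^{|\xi|^2/8k}\Re W$. It is a sum of squared moduli of holomorphic functions when this operator is positive, that is, when $|c|\le e^{-|\xi|^2/8k}$. A weight with $\gamma$ derivatives may contain waves of amplitude $|\xi|^{-\gamma}$, for which $c$ is about $k|\xi|^{-\gamma}$. If $\gamma>2$, the inequality then holds for $|\xi|$ up to about
\begin{equation}\label{eq:Lambda}
\Lambda_k:=2\sqrt{(\gamma-2)\,k\log k}.
\end{equation}

We prove that this is the true threshold on every $(X,L)$. Write $C^\gamma_*$ for the H\"older--Zygmund class, which is the usual H\"older class when $\gamma$ is not an integer.

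\begin{thm}\label{thm:rate}
Let $\phi$ be a K\"ahler weight and let $\gamma>2$. The following are equivalent:
\begin{itemize}
\item[(i)] $\phi\in C^\gamma_*$, or equivalently $\omega_\phi\in C_*^{\gamma-2}$;
\item[(ii)] $E_k(\phi)=O\big((k\log k)^{-\gamma/2}\big)$;
\item[(iii)] $E_k(\omega_\phi)=O\big((k\log k)^{-(\gamma-2)/2}\big)$.
\end{itemize}
\end{thm}

The constant in \eqref{eq:Lambda} is also exact. Let $g_\phi$ be the Riemannian metric $g_\phi(v,v)=\sum\phi_{i\bar j}v_i\bar v_j$, so that $|z|^2$ gives the Euclidean metric. Given a smooth Riemannian metric $g$, let $V_\lambda(g)$ be the span of the real Laplace eigenfunctions with eigenvalue at most $\lambda^2$. Fix a smooth weight $\phi_0$ and set
$$P_\lambda(\phi,g)=\inf_{f\in\phi_0+V_\lambda(g)}\ \sup_X|\phi-f|.$$
Another choice of $\phi_0$ changes this by $O(\lambda^{-\infty})$.

\begin{thm}\label{thm:sharp}
Let $\phi\in C^\gamma_*$ be a K\"ahler weight, with $\gamma>2$, and let $g_\pm$ be smooth Riemannian metrics with $g_-<g_\phi<g_+$. Then there is a $\delta>0$ such that for all large $k$,
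$$P_{\Lambda_k}(\phi,g_+)-k^{-\gamma/2-\delta}\ \le\ E_k(\phi)\ \le\ P_{\Lambda_k}(\phi,g_-)+k^{-\gamma/2-\delta}.$$
\end{thm}

\begin{rmk}
The nearest earlier results that we know of are in one real variable. Lorentz \cite{Lo} approximated positive $C^\alpha$ functions on $[0,1]$ to order $k^{-\alpha/2}$ by polynomials of degree $k$ with positive Bernstein coefficients. These correspond to circle invariant Fubini--Study weights on $\mathbb P^1$. He also stated a converse, which Holtz, Nazarov and Peres \cite{HNP} disproved; they obtained a characterisation by imposing a monotonicity condition on the approximants. Theorem \ref{thm:rate} needs no such condition, because of the logarithm. A similar gain from $k$ to $k\log k$ is familiar in statistics \cite{WY}, and $\sqrt{k\log k}$ occurs in Christ's off-diagonal bounds for Bergman kernels \cite{Ch}.
\end{rmk}

\begin{rmk}
For $\gamma<2$ the behaviour is different. Every H\"older weight with semipositive curvature current has $E_k(\phi)=O(k^{-1}\log k)$ by \cite[theorem 1.3]{DMM}. We show in Proposition \ref{prop:low} that this cannot be improved for any $\gamma<2$, whatever approximants are used.
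\end{rmk}

The proof compares $e^{ku}$ with $e^{k\psi}$, where $\psi$ is $\phi$ smoothed at a scale a little larger than $k^{-1/2}$. Their ratio is so close to $1$ that the problem becomes linear. After some Fourier analysis in Section \ref{sec:band}, we show in Section \ref{sec:local} that the Cauchy--Schwarz inequality limits the frequencies of this ratio, and that conversely a ratio with lower frequencies defines an almost holomorphic positive kernel. In Section \ref{sec:global} we make the kernel holomorphic. Cutting off a local kernel and correcting it by the H\"ormander estimate is a method used in \cite{BBS}. Deducing positivity of a hermitian kernel from its closeness to the reproducing kernel is an idea of Catlin and D'Angelo \cite{CD}.

Since $g_\pm$ can be taken arbitrarily close to $g_\phi$, Theorem \ref{thm:sharp} gives exact asymptotics. Recall that Bernstein's constant is
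$$\beta_\gamma=\inf_H\ \sup_{t\in\R}\big||t|^\gamma-H(t)\big|,$$
where $H$ runs over entire functions of exponential type at most $1$. It is finite, and is positive unless $\gamma$ is an even integer \cite{Be,Lu}.

\begin{cor}
Let $q$ be a smooth real function on $X$ having $0$ as a regular value, with $Z=q^{-1}(0)$ nonempty. If $\gamma>2$ and $\phi=\phi_0+|q|^\gamma$ is K\"ahler, then
$$\lim_{k\to\infty}(k\log k)^{\gamma/2}E_k(\phi)=\beta_\gamma\left(\frac{\max_Z|dq|_{g_\phi}}{2\sqrt{\gamma-2}}\right)^{\!\gamma}.$$
\end{cor}
\begin{proof}
By Lemma \ref{lem:bernstein} below, $\lambda^\gamma P_\lambda(\phi,g_\pm)$ tends to $\beta_\gamma\max_Z|dq|_{g_\pm}^\gamma$. Apply Theorem \ref{thm:sharp}, and then let $g_\pm$ tend uniformly to $g_\phi$.
\end{proof}

\subsection*{Interpretation using interference}
The following picture is not needed in the proofs. A hermitian form on $H^0(L^k)$ can be thought of as a matrix of couplings between sections concentrated at points of $X$. Two such sections centred a distance $d$ apart interfere with frequency $2kd$, and their product has size $e^{-kd^2/4}$ halfway between them. Summing a translation invariant family of these products gives a wave of size $e^{-kd^2/2}$. An indefinite form can compensate for this with a huge coupling. A positive form cannot, since its diagonal entries dominate the others. So a wave whose amplitude is a power of $k$ is available only when $d$ is at most a multiple of $\sqrt{\log k/k}$. Although $\B_k$ has about $k^{2n}$ parameters, it therefore approximates $C^\gamma_*$ weights only as well as a linear space of dimension about $(k\log k)^n$.

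\medskip\noindent\textbf{Conventions:} An unadorned $\|\cdot\|$ is the supremum norm, and ``within'' always refers to this norm. Laplacians are nonnegative operators, and $g_0$ is the Euclidean metric of a chart. We write $O(k^{-\infty})$ for a quantity that is $O(k^{-N})$ for all $N$. Positive constants $c,C$ are independent of $k$ and may change from line to line, and $k$ is always assumed large.

\section{Band-limited functions}\label{sec:band}

Let $\E_\lambda$ be the space of bounded real functions on $\C^n=\R^{2n}$ whose Fourier transform is supported in $\{|\xi|\le\lambda\}$. Each $F\in\E_\lambda$ extends to an entire function on the complexification of $\R^{2n}$. Let $F(z,w)$ be its value at the point with real part $(z+w)/2$ and imaginary part $(z-w)/2i$, both regarded as vectors in $\R^{2n}$. Then $F(z,w)$ is holomorphic in $z$ and antiholomorphic in $w$, with $F(z,z)=F(z)$ and $F(w,z)=\overline{F(z,w)}$. The standard bound for functions of exponential type reads
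\begin{equation}\label{eq:type}
|F(z,w)|\le e^{\lambda|z-w|/2}\|F\|.
\end{equation}

Fix $0<\eta<1/10$ and a smooth even real function $\kappa$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge1+\eta$. The Fourier multiplier $S_\lambda=\kappa(D/\lambda)$ maps bounded real functions into $\E_{(1+\eta)\lambda}$, with norm independent of $\lambda$. It fixes polynomials, and it fixes $\E_\mu$ for $\mu<\lambda$. The Paley--Wiener estimate for its kernel shows that if $F$ has polynomial growth then, for every $N$,
\begin{equation}\label{eq:kernel}
|(S_\lambda F)(z,w)|\le C_N\,e^{\lambda|z-w|}\int\frac{\lambda^{2n}|F(x)|\,dx}{\big(1+\lambda|x-\frac{z+w}2|\big)^N}.
\end{equation}

A bounded function $F$ belongs to $C^\gamma_*$ if and only if it is within $O(\lambda^{-\gamma})$ of $\E_\lambda$. In that case $\|F-S_\lambda F\|_{C^m}=O(\lambda^{m-\gamma})$ for integers $0\le m<\gamma$; see \cite[section 2.5]{Tr}. In particular a fixed $\chi\in C_c^\infty$ is within $O(\lambda^{-\infty})$ of $\E_\lambda$. On $X$ the class $C^\gamma_*$ is defined using charts.

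\begin{lem}\label{lem:charts}
Let $g$ be a smooth metric on $X$, let $U$ be a smooth chart, and fix $a>0$ and a real $\chi\in C_c^\infty(U)$.
\begin{itemize}
\item[(a)] If $g<a^2g_0$ on $U$ and $f\in V_\lambda(g)$, then $\chi f$ is within $O(\lambda^{-\infty})\|f\|$ of $\E_{a\lambda}$.
\item[(b)] If $g>a^2g_0$ on $U$ and $F\in\E_{a\lambda}$, then $\chi F$ is within $O(\lambda^{-\infty})\|F\|$ of $V_\lambda(g)$.
\end{itemize}
\end{lem}
\begin{proof}
Put $h=1/\lambda$. For $b\in C_c^\infty(\R)$, the operator $b(h^2\Delta_g)$ is a semiclassical pseudodifferential operator. Its principal symbol is $b(|\xi|_g^2)$, and its lower order symbols are supported where $|\xi|_g^2\in\supp b'$ \cite[proposition 2.1]{BGT}. A product of operators whose full symbols have disjoint supports is smoothing and $O(h^\infty)$ \cite{Zw}.

In (a), the set $\{|\xi|_g\le1\}$ over $\supp\chi$ is compact in $\{|\xi|<a\}$. So we can choose $b$ equal to $1$ on $[0,1]$, and an even real $c\in C_c^\infty(\{|\xi|<a\})$, for which $(1-c(hD))\,\chi\,b(h^2\Delta_g)$ is such a product. Apply it to $f=b(h^2\Delta_g)f$.

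In (b), choose $c$ equal to $1$ near $\{|\xi|\le a\}$, and a real $b$ supported in $(-1,1)$, for which $(1-b(h^2\Delta_g))\,\chi\,c(hD)$ is such a product. Apply it to $F=c(hD)F$.
\end{proof}

Suppose that $\phi\in C^\gamma_*$. Take a partition of unity $\chi_j$ subordinate to finitely many charts, and cutoffs $\theta_j$ in these charts equal to $1$ near $\supp\chi_j$. If $c>0$ is small then, by Lemma \ref{lem:charts}(b), the weight
$$f_\lambda=\phi_0+\sum_j\chi_j\,S_{c\lambda}\big(\theta_j(\phi-\phi_0)\big)$$
is within $O(\lambda^{-\infty})$ of $\phi_0+V_\lambda(g)$. It satisfies
\begin{equation}\label{eq:jackson}
\|f_\lambda-\phi\|_{C^m}=O(\lambda^{m-\gamma})\ \text{ for }m<\gamma,\qquad\|f_\lambda-\phi_0\|_{C^m}=O(\lambda^m)\ \text{ for all }m.
\end{equation}
In particular $P_\lambda(\phi,g)=O(\lambda^{-\gamma})$, and any fixed smooth function is within $O(\lambda^{-\infty})$ of $V_\lambda(g)$.

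We will also use Jackson's inequality with a growing number of derivatives. To get the constant in \eqref{eq:Lambda}, no exponential factor in this number may be lost.

\begin{lem}\label{lem:factorial}
Let $K$ be a compact subset of an open set $U\subset\R^{2n}$, let $m\ge2n$ be an integer, and let $0<t\le1/m$. Suppose that $G$ is a smooth real function on $U$ with
$$|\partial_e^{\,l}G|\le B\,l!\,t^{-l}$$
for all unit vectors $e$ and $0\le l\le2m$. Then for each $\lambda>0$ there is an $F\in\E_{(1+\eta)\lambda}$ with $\|F\|\le C\|G\|$ and
$$|G-F|\le C\,m^{4n}B\,(2m)!\,(t\lambda)^{-2m}\quad\text{on }K.$$
Here $C$ depends only on $K$, $U$ and $\kappa$.
\end{lem}
\begin{proof}
Convolve the indicator function of a neighbourhood of $K$ with $2m$ mollifiers of radius $c/m$. This gives $\theta\in C_c^\infty(U)$, equal to $1$ on $K$, with $|\partial_e^{\,l}\theta|\le(C_1m)^l$ for $0\le l\le2m$. By the Leibniz rule,
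$$|\partial_e^{2m}(\theta G)|\le B\,(2m)!\,t^{-2m}\sum_l\frac{(C_1mt)^l}{l!}\le e^{C_1}B\,(2m)!\,t^{-2m}.$$
The average of $(e\cdot\xi)^{2m}$ over unit vectors $e$ is $c_m|\xi|^{2m}$, and integrating over the cap $e_1\ge1-1/m$ shows that $c_m\ge c\,m^{-2n}$. Hence
$$\|\Delta^m(\theta G)\|\le C\,m^{2n}B\,(2m)!\,t^{-2m}.$$
Now $1-S_\lambda=\lambda^{-2m}M(D/\lambda)\Delta^m$, where $M=(1-\kappa)|\xi|^{-2m}$. As $M$ vanishes on the unit ball, its Sobolev $H^{2n}$-norm is at most $Cm^{2n}$, and this bounds the $L^1$-norm of its convolution kernel. So $F=S_\lambda(\theta G)$ has the required properties.
\end{proof}

The last lemma of this section is used only for the corollary in the introduction.

\begin{lem}\label{lem:bernstein}
Let $\phi=\phi_0+|q|^\gamma$, where $0$ is a regular value of $q$ and $Z=q^{-1}(0)\neq\emptyset$. For a smooth metric $g$, put $M=\max_Z|dq|_g$. Then $\lambda^\gamma P_\lambda(\phi,g)\to\beta_\gamma M^\gamma$.
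\end{lem}
\begin{proof}
Fix $a>1$. Compose $q$ with a smooth odd function that is the identity near $0$, has derivative in $[0,1]$, and is locally constant outside a small interval. This changes $|q|^\gamma$ by a smooth function, so for the upper bound we may assume that $|dq|_g<aM$ on all of $X$.

Let $H$ be real on $\R$ and of type at most $1$, with $\big||t|^\gamma-H(t)\big|\le\beta'$. By the Paley--Wiener--Schwartz theorem, $H(t)$ is the pairing of $e^{ist}$ with a distribution in $s$ supported in $[-1,1]$. Put $\mu=\lambda/(aM)$. Choose a real $b\in C_c^\infty(-1,1)$ equal to $1$ near the range of $|s\,dq|_g^2/(aM)^2$, for all $s$ in a neighbourhood of $[-1,1]$. The symbol of $1-b(\lambda^{-2}\Delta_g)$ vanishes near the graph of $s\,dq/(aM)$, so this operator maps $e^{is\mu q}$ and each of its $s$-derivatives to $O(\lambda^{-\infty})$, uniformly in $s$. Thus $\mu^{-\gamma}H(\mu q)$ is within $O(\lambda^{-\infty})$ of $V_\lambda(g)$, and
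$$P_\lambda(\phi,g)\le\beta'(aM/\lambda)^\gamma+O(\lambda^{-\infty}).$$

For the lower bound, take coordinates centred at a point of $Z$ where $|dq|_g=M$, with $x_1=q/M$ and $g=g_0$ at the origin. Shrink the chart so that $g<a^2g_0$, and let $0\le\chi\le1$ be a cutoff equal to $1$ near the origin. By Lemma \ref{lem:charts}(a), $M^\gamma\chi|x_1|^\gamma$ is within $P_\lambda(\phi,g)+O(\lambda^{-\infty})$ of $\E_{a\lambda}$. Restrict to the $x_1$-axis. There $(1-\chi)|x_1|^\gamma$ is smooth and its derivatives of order greater than $\gamma$ are bounded, so it is within $O(\lambda^{-\infty})$ of an entire function of type $a\lambda$. Rescaling gives
$$\beta_\gamma\big(M/(a\lambda)\big)^\gamma\le P_\lambda(\phi,g)+O(\lambda^{-\infty}).$$
Finally let $a\to1$ and $\beta'\to\beta_\gamma$.
\end{proof}

\section{Local estimates}\label{sec:local}

In this section $U$ is a ball in $\C^n$, $\gamma>2$, and $\phi\in C^\gamma_*(\C^n)$ is a real function with
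\begin{equation}\label{eq:pinch}
(1-\eta)g_0\le g_\phi\le(1+\eta)g_0\quad\text{on }U.
\end{equation}
Constants depend on $\phi$ only through an upper bound for its $C^\gamma_*$-norm. Put
$$r=k^{-1/2}\log k,\qquad\eps=kr^\gamma=k^{-(\gamma-2)/2}(\log k)^\gamma,\qquad\psi=S_{1/r}\phi,$$
so that $k\|\psi-\phi\|\le C\eps$. For $z\in U$ write $|v|_z$ for the norm defined by $g_\phi$ at $z$, and let
$$p_z(v)=\sum\phi_i(z)v_i+\tfrac12\sum\phi_{ij}(z)v_iv_j$$
be the holomorphic part of the second order Taylor polynomial.

\begin{lem}
Uniformly for $z,w\in U$ with $|z-w|\le r$,
\begin{align}
\psi(z,w)-\phi(w)&=-p_z(w-z)-|w-z|_z^2+o(1/k),\label{eq:phase}\\
\Re\psi(z,w)&=\tfrac12\phi(z)+\tfrac12\phi(w)-\tfrac12|w-z|_z^2+o(1/k).\label{eq:gauss}
\end{align}
\end{lem}
\begin{proof}
Fix $0<\sigma<\min(1,\gamma-2)$, and note that $r^{2+\sigma}=o(1/k)$. The Taylor polynomial
$$T(z+v)=\phi(z)+2\Re p_z(v)+|v|_z^2$$
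differs from $\phi(z+v)$ by at most $C|v|^{2+\sigma}$. Since $S_{1/r}T=T$, applying \eqref{eq:kernel} to $\phi-T$ gives
$$\psi(z,w)=T(z,w)+O(r^{2+\sigma})=\phi(z)+\overline{p_z(w-z)}+O(r^{2+\sigma}).$$
Both formulae follow on comparing this with $\phi(w)=T(w)+O(r^{2+\sigma})$.
\end{proof}

We first bound the frequencies of a sum of squares. The number of squares plays no role.

\begin{prop}\label{prop:inverse}
Fix $b>0$ and a compact set $K\subset U$, and put $\lambda=\sqrt{8(1+\eta)\,b\,k\log k}$. Let $u=\frac1k\log\sum|s_j|^2$ for finitely many holomorphic functions $s_j$ on $U$, and suppose that $|u-\phi|\le r^\gamma$ on $U$. Then there is an $F\in\E_{(1+\eta)\lambda}$ with $\|F\|\le C$ and
$$|u-F|\le\frac Ck\Big(\eps^2+k^{-b}(\log k)^C\Big)\quad\text{on }K.$$
\end{prop}
\begin{proof}
Set
$$G(z,w)=e^{-k\psi(z,w)}\sum_js_j(z)\overline{s_j(w)}\ -\ 1.$$
Its restriction $G(z)=e^{k(u-\psi)}-1$ to the diagonal is $O(\eps)$, so
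\begin{equation}\label{eq:linear}
u=\psi+G/k+O(\eps^2/k).
\end{equation}
Write $k'=(1+\eta)k$. The Cauchy--Schwarz inequality bounds the sum defining $G(z,w)$ by $e^{k(u(z)+u(w))/2}$. So by \eqref{eq:gauss} and \eqref{eq:pinch},
$$|G(z,w)|\le Ce^{k'|z-w|^2/2}\quad\text{for }|z-w|\le r.$$

Take $m=\lfloor\lambda^2/8k'\rfloor=\lfloor b\log k\rfloor$ and $t=\sqrt{m/2k'}$. For large $k$ we have $m\ge2n$ and $t\le\min(r/2,1/m)$. Fix a ball $U'$ with $K\subset U'\Subset U$. For $x\in U'$ and a unit vector $e$, the function $\zeta\mapsto G(x+\zeta e,\,x+\bar\zeta e)$ is holomorphic on $|\zeta|\le t$, and equals $G(x+\zeta e)$ for real $\zeta$. It is bounded by $B=Ce^{2k't^2}=Ce^m$. By Cauchy's estimates, Lemma \ref{lem:factorial} therefore applies to $G$ on $U'$. Stirling's formula gives
$$B\,(2m)!\,(t\lambda)^{-2m}\le C\sqrt m\left(\frac{8k'm}{e\lambda^2}\right)^{\!m}\le C\sqrt m\,e^{-m}\le C\sqrt m\,k^{-b}.$$
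So on $K$ the function $G$ is within $Ck^{-b}(\log k)^C$ of some $F_1\in\E_{(1+\eta)\lambda}$ with $\|F_1\|\le C\eps$. As $1/r\le\lambda$, the function $F=\psi+F_1/k$ lies in $\E_{(1+\eta)\lambda}$, and \eqref{eq:linear} gives the estimate.
\end{proof}

In the other direction we build a kernel with a prescribed diagonal. Let $dV$ be the volume form of $g_\phi$. For a function $A$ on $U\times U$ write $|A|_k=|A(z,w)|\,e^{-k(\phi(z)+\phi(w))/2}$, and let $\Lambda=\Lambda_k$ be as in \eqref{eq:Lambda}.

\begin{prop}\label{prop:kernel}
Fix a real $\chi\in C_c^\infty(U)$ and $a>0$ with $a^2<1-\eta$. Let $f=f_k$ be continuous real functions on $U$ such that $|f-\phi|\le r^\gamma$ and $\chi f$ is within $O(k^{-\infty})$ of $\E_{a\Lambda}$. Then there are $A=A_k\in C_c^\infty(U\times U)$, with $A(w,z)=\overline{A(z,w)}$, such that
\begin{itemize}
\item[(a)] $A(z,z)=e^{kf(z)}\big(\chi(z)+O(\eps^2)\big)$;
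\item[(b)] $|\bar\partial_zA|_k$ and $|\partial_wA|_k$ are $O(k^{-\infty})$;
\item[(c)] uniformly over holomorphic $s$ with $\int_U|s|^2e^{-k\phi}dV\le1$,
\end{itemize}
$$\Big(\frac k\pi\Big)^n\!\iint A(z,w)\,\overline{s(z)}\,s(w)\,e^{-k\phi(z)-k\phi(w)}\,dV\,dV=\int\chi|s|^2e^{-k\phi}dV+o(1).$$
\end{prop}
\begin{proof}
Let $\chi_1=S_{1/r}\chi$, so $\chi_1=\chi+O(k^{-\infty})$. The product $\chi_1\psi$ lies in $\E_{3/r}\subset\E_{a\Lambda}$. By the hypothesis on $f$, there is therefore an $H\in\E_{a\Lambda}$ with
$$H=k\chi\,(f-\psi)+O(k^{-\infty}),\qquad\|H\|\le C\eps.$$
Choose a real $\theta\in C_c^\infty(U)$ equal to $1$ near $\supp\chi$. Choose an even real $\tau\in C_c^\infty(\{|v|<1\})$ equal to $1$ for $|v|\le1/2$. Define
$$A(z,w)=\theta(z)\,\theta(w)\,\tau\Big(\frac{z-w}r\Big)\,e^{k\psi(z,w)}\big(\chi_1(z,w)+H(z,w)\big).$$
Then (a) holds because $1+k(f-\psi)=e^{k(f-\psi)}+O(\eps^2)$.

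Write $d=|z-w|$, so $d\le r$ on the support of $A$. By \eqref{eq:gauss}, \eqref{eq:pinch} and \eqref{eq:type},
\begin{equation}\label{eq:three}
|e^{k\psi}|_k\le Ce^{-(1-\eta)kd^2/2},\qquad|\chi_1(z,w)|\le C,\qquad|H(z,w)|\le C\eps\,e^{a\Lambda d/2}.
\end{equation}
The maximum over $d$ of $a\Lambda d/2-(1-\eta)kd^2/2$ is
$$\frac{a^2\Lambda^2}{8(1-\eta)k}=\frac{a^2}{1-\eta}\cdot\frac{\gamma-2}2\,\log k.$$
Since $a^2<1-\eta$ and $\eps=k^{-(\gamma-2)/2}(\log k)^\gamma$, there is a $c>0$ such that
\begin{equation}\label{eq:small}
|e^{k\psi}H|_k\le k^{-c}\quad\text{for }d\le r.
\end{equation}

In (b) the derivatives fall only on the cutoffs. Where $\tau$ is differentiated we have $r/2\le d\le r$, and \eqref{eq:three} gives a bound $Cr^{-1}\exp(-c(\log k)^2+C(\log k)^{3/2})$. Where $\theta$ is differentiated, the midpoint of $z$ and $w$ is at a fixed distance from $\supp\chi$. The function $\chi_1+H$ is bounded, is fixed by $S_\Lambda$, and is $O(k^{-\infty})$ off $\supp\chi$. By \eqref{eq:kernel}, its value at $(z,w)$ is $O(k^{-\infty})e^{\Lambda d}$. As $e^{\Lambda d}|e^{k\psi}|_k\le k^C$, this proves (b).

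For (c), call a kernel $R$ supported in $\{d\le r\}$ negligible if $|R|_k\le o(1)e^{-ckd^2}+Ck^{-c}$. Since $k^{-c}r^{2n}=o(k^{-n})$, Schur's test shows that such a kernel contributes $o(1)$ to the left side of (c). The part of $A$ containing $H$ is negligible by \eqref{eq:small}. By \eqref{eq:kernel} applied to $\chi-\chi(z)$, we have $\chi_1(z,w)=\chi(z)+O(r)$. The region $|w-z|_z>r/4$ is negligible by \eqref{eq:three}, and on its complement all the cutoffs equal $1$ when $z\in\supp\chi$. So by \eqref{eq:phase} we may replace $A(z,w)e^{-k\phi(w)}dV(w)$ by
$$\chi(z)\,e^{-kp_z(w-z)}\,e^{-k|w-z|_z^2}\,dV_z(w)\quad\text{on }\{|w-z|_z\le r/4\},$$
where $dV_z$ is the constant volume form of $|\cdot|_z$. The function $s(w)e^{-kp_z(w-z)}$ is holomorphic in $w$. By the mean value property, the $w$-integral is thus $(\pi/k)^n(1-o(1))\,\chi(z)s(z)$, and (c) follows.
\end{proof}

\section{Global approximation}\label{sec:global}

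Let $\phi$ and $g_\pm$ be as in Theorem \ref{thm:sharp}. Choose $\eta$ so small that $g_-<(1-2\eta)g_\phi$ and $g_+>(1+\eta)^4g_\phi$. About each point take holomorphic coordinates with $g_\phi=g_0$ at that point, and a frame of $L$. We obtain finitely many coordinate balls $U_j$ covering $X$, on which \eqref{eq:pinch} holds and
\begin{equation}\label{eq:cover}
g_-<(1-2\eta)g_0,\qquad g_+>(1+\eta)^4g_0.
\end{equation}
Cutting off the local expression for $\phi$ outside a neighbourhood of $\overline{U_j}$ puts us in the situation of Section \ref{sec:local}. Let $\chi_j$ be a partition of unity subordinate to the $U_j$.

\begin{prop}\label{prop:direct}
If $f=f_k\in\phi_0+V_{\Lambda_k}(g_-)$ and $\|f-\phi\|\le r^\gamma$, then there is a $u\in\B_k$ with $\|u-f\|\le C\eps^2/k$.
\end{prop}
\begin{proof}
By \eqref{eq:cover} and Lemma \ref{lem:charts}(a), Proposition \ref{prop:kernel} applies in each $U_j$, with $\chi=\chi_j$ and $a^2=1-2\eta$. Using the frames, regard the resulting kernels as sections of $L^k\boxtimes\bar L^k$ over $X\times\bar X$, and let $A$ be their sum. Let $Q$ be the orthogonal projection of $A$ onto the holomorphic sections $H^0(L^k)\otimes\overline{H^0(L^k)}$, for the $L^2$-norm defined by $\phi$ and $dV$. In an orthonormal basis $\{s_i\}$,
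$$Q(z,w)=\sum a_{ij}\,s_i(z)\overline{s_j(w)},\qquad a_{ij}=\iint A\,\overline{s_i(z)}\,s_j(w)\,e^{-k\phi(z)-k\phi(w)}\,dV\,dV.$$
The matrix $(a_{ij})$ is hermitian. Summing Proposition \ref{prop:kernel}(c) over the charts shows that it is $(\pi/k)^n(I+o(1))$ in operator norm, so it is positive definite. Diagonalising it, we find that $u=\frac1k\log Q(z,z)$ belongs to $\B_k$.

The difference $A-Q$ is the $L^2$-minimal solution $v$ of $\bar\partial v=\bar\partial A$ on $X\times\bar X$. The weight $\phi(z)+\phi(w)$ has strictly positive curvature, so the H\"ormander estimate and Proposition \ref{prop:kernel}(b) give $\|A-Q\|_{L^2}=O(k^{-\infty})$. A smooth function $v$ on a polydisc of radius $\rho$ about $0\in\C^N$ satisfies
$$|v(0)|\le C\big(\rho\,\|\bar\partial v\|+\rho^{-N}\|v\|_{L^2}\big);$$
see the proof of \cite[lemma 4.1]{RT}. Apply this with $N=2n$ and $\rho=1/k$, a scale on which $k\phi$ varies by $O(1)$. We get $|A-Q|_k=O(k^{-\infty})$ pointwise. By Proposition \ref{prop:kernel}(a), it follows that $Q(z,z)=e^{kf}(1+O(\eps^2))$.
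\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Fix $0<\delta<\eta(\gamma-2)/2$. Then
$$\eps^2/k=k^{1-\gamma}(\log k)^{2\gamma}=o(k^{-\gamma/2-\delta}).$$
By \eqref{eq:jackson} we have $P_{\Lambda_k}(\phi,g_-)=O(\Lambda_k^{-\gamma})=o(r^\gamma)$. So Proposition \ref{prop:direct} applies to a best approximation $f$, which proves the upper bound.

For the lower bound take $u\in\B_k$ with $\|u-\phi\|\le E_k(\phi)+k^{-\gamma}$. This is at most $r^\gamma$, by the upper bound. Apply Proposition \ref{prop:inverse} in $U_j$ with $K=\supp\chi_j$ and $b=(1+\eta)(\gamma-2)/2$, so that $\lambda=(1+\eta)\Lambda_k$. We obtain uniformly bounded functions $F_j\in\E_{(1+\eta)^2\Lambda_k}$ with $\chi_j(u-F_j)=o(k^{-\gamma/2-\delta})$. By \eqref{eq:cover} and Lemma \ref{lem:charts}(b), $\chi_jF_j$ is within $O(k^{-\infty})$ of $V_{\Lambda_k}(g_+)$. So is the fixed smooth function $\chi_j\phi_0$. Hence $u-\phi_0=\sum_j\chi_j(u-\phi_0)$ is within $o(k^{-\gamma/2-\delta})$ of $V_{\Lambda_k}(g_+)$, and the lower bound follows.
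\end{proof}

To deal with curvature forms, and with weights whose smoothness is not known in advance, we need a crude bound on derivatives.

\begin{lem}\label{lem:crude}
Suppose that $u_k\in\B_k$ is within $O(1/k)$ of a weight $v_k$, where $v_k-\phi_0$ and $\omega_{v_k}$ are uniformly bounded. Then $\|u_k-\phi_0\|_{C^m}=O(k^{(m+1)/2})$ for each $m$.
\end{lem}
\begin{proof}
The functions $v_k-\phi_0$ have bounded Laplacian, so they are bounded in $C^{1,\nu}$ for each $\nu<1$. Put $\rho=k^{-1/(1+\nu)}$. On a coordinate ball of radius $\rho$ about any point we then have $ku_k=2\Re\ell+O(1)$, with $\ell$ a holomorphic affine function whose coefficients are $O(k)$. If $\mathbf s$ is the vector of sections defining $u_k$, the norm of the holomorphic map $e^{-\ell}\mathbf s$ is bounded above and below on this ball. By Cauchy's estimates its derivatives of order $j$ at the centre have norm $O(\rho^{-j})$. The same follows for $\log|e^{-\ell}\mathbf s|^2=ku_k-2\Re\ell$. Now take $\nu$ close to $1$.
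\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
The two conditions in (i) are equivalent by elliptic regularity. Assume (i). Then (ii) follows from Theorem \ref{thm:sharp} and \eqref{eq:jackson}.

For (iii), let $f=f_{\Lambda_k}$ be as in \eqref{eq:jackson}, with $g=g_-$. Proposition \ref{prop:direct}, applied to a weight within $O(k^{-\infty})$ of $f$, gives $u\in\B_k$ with $\|u-f\|\le C\eps^2/k$. Lemma \ref{lem:crude} with $v_k=\phi$, together with \eqref{eq:jackson}, gives $\|u-f\|_{C^m}=O(k^{(m+1)/2})$. By interpolation,
$$\|u-f\|_{C^2}\le C_m\,(\eps^2/k)^{1-2/m}\,k^{(m+1)/m}.$$
The exponent of $k$ here tends to $2-\gamma$ as $m\to\infty$, so for large $m$ the right side is $o(\Lambda_k^{2-\gamma})$. As $\|f-\phi\|_{C^2}=O(\Lambda_k^{2-\gamma})$, we get (iii).

\medskip
Conversely, assume (ii) or (iii). Let $k$ run over powers of $2$, and choose $u_k\in\B_k$ achieving the stated rate. In case (iii), add a constant to $u_k$ so that $u_k-\phi$ has mean zero; then $\|u_k-\phi\|_{C^1}=O(\Lambda_k^{2-\gamma})$ by elliptic regularity. Lemma \ref{lem:crude} applies, with $v_k=\phi$ in case (ii) and $v_k=u_k$ in case (iii).

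We first show that $\phi$ is almost as smooth as claimed. Fix a non-integer $\gamma'$ with $\gamma/2+1<\gamma'<\gamma$. The differences $w_k=u_{2k}-u_k$ are $O(k^{(m+1)/2})$ in $C^m$. They also satisfy $\|w_k\|=O(k^{-\gamma/2})$ in case (ii), and $\|\partial\bar\partial w_k\|=O(k^{1-\gamma/2})$ in case (iii). Interpolate to bound $w_k$ in $C^{\gamma'}$ in the first case. In the second, bound $\partial\bar\partial w_k$ in $C^{\gamma'-2}$ and use the Schauder estimate. Either way the exponent of $k$ tends to $(\gamma'-\gamma)/2<0$ as $m\to\infty$. So $u_k\to\phi$ in $C^{\gamma'}$.

Every point therefore has a coordinate ball $U$ on which \eqref{eq:pinch} holds for all $u_k$ with $k$ large. Fix a real $\chi\in C_c^\infty(U)$. Apply Proposition \ref{prop:inverse} with $u_k$ in the roles of both $u$ and $\phi$, with $\gamma'$ in place of $\gamma$, and with $b=\gamma$. The constants are uniform because the $u_k$ are bounded in $C^{\gamma'}$. We obtain $C_1$ and uniformly bounded $F_k\in\E_{C_1\Lambda_k}$ such that, on $\supp\chi$,
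$$|u_k-F_k|\le Ck^{1-\gamma'}(\log k)^C=O(\Lambda_k^{-\gamma}).$$
Put $\mu=3C_1\Lambda_k$. The product $\chi F_k$ is within $O(k^{-\infty})$ of $\E_{2C_1\Lambda_k}$, which $S_\mu$ fixes. Hence $(1-S_\mu)(\chi u_k)=O(\mu^{-\gamma})$.

We also have $(1-S_\mu)v=O(\mu^{-\gamma})$ for $v=\chi(\phi-u_k)$. In case (ii) this is immediate. In case (iii) it follows from $\|\Delta v\|=O(\mu^{2-\gamma})$ and the inequality $\|(1-S_\mu)v\|\le C\mu^{-2}\|\Delta v\|$, which holds because $(1-\kappa)|\xi|^{-2}$ has an integrable kernel.

Thus $\chi\phi$ is within $O(\mu^{-\gamma})$ of $\E_{(1+\eta)\mu}$. Consecutive values of $\mu$ have bounded ratio, so $\chi\phi\in C^\gamma_*$, which is (i).
\end{proof}

We finish with the example promised in the introduction.

\begin{prop}\label{prop:low}
For $0<\gamma<2$ there is a weight $\phi\in C^\gamma_*$, whose curvature current dominates a K\"ahler form, such that $\limsup_k\,kE_k(\phi)/\log k>0$.
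\end{prop}
\begin{proof}
Take $\phi_0$ to be K\"ahler, and choose a chart and frame in which $\phi_0=O(|z|^2)$. Let $k_1$ be a large integer, $k_{j+1}=2^{k_j}$ and $\rho_j=k_j^{-1/\gamma}$. With $\chi\ge0$ a cutoff equal to $1$ near the origin, set
$$\phi=\phi_0+\chi\sum_j\frac1{2k_j}\log\big(|z|^2+\rho_j^2\big).$$
The sum converges uniformly and is plurisubharmonic, and it is small in $C^2$ away from the origin. So $\omega_\phi\ge\omega_{\phi_0}/2$ if $k_1$ is large. The second differences of the $j$th term with step $t$ are at most $C\rho_j^\gamma(t/\rho_j)^2$ for $t\le\rho_j$, and at most $C\rho_j^\gamma(1+\log(t/\rho_j))$ for $t\ge\rho_j$. These bounds sum to $O(t^\gamma)$, so $\phi\in C^\gamma_*$.

Let $k=k_j$ with $j$ large, and put $\rho=\rho_j$ and $R=k^{-1/2}\rho_{j-1}$, so that $R/\rho=k^{1/\gamma-1/2-o(1)}$. On $\rho\le|z|\le R$, the weight $\phi_0$ and the terms other than the $j$th together vary by $O(1/k)$. Hence $k\phi=c_j+\log|z|+O(1)$ there, for a constant $c_j$.

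Given $u\in\B_k$ with $\|u-\phi\|=E$, let $m(t)$ be the mean of $e^{ku-c_j}$ over the circle of radius $t$ in the $z_1$-axis. Then $C^{-1}e^{-kE}t\le m(t)\le Ce^{kE}t$ for $\rho\le t\le R$. But $m$ is a power series in $t^2$ with nonnegative coefficients, so
$$m(t)\le m(\rho)+(t/R)^2\,m(R).$$
Taking $t=\sqrt{\rho R}$ gives $e^{2kE}\ge c\sqrt{R/\rho}$. Therefore $kE_k(\phi)\ge\frac14\big(\frac1\gamma-\frac12-o(1)\big)\log k$ for $k=k_j$.
\end{proof}

\end{document}
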